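\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{pr}[defi]{Proposition}
\newtheorem{re}[defi]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\mult}{mult}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\title[On the structure of the group of automorphisms]{On the structure of the group of automorphisms of an algebraic variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14R20, 14J50, 14E30, 20F65}

\begin{document}

\begin{abstract}
Consider an arbitrary variety $X$ over an algebraically closed field of characteristic zero. We prove that $\Aut(X)$ acts on a finite-dimensional contractible complex with stabilizers of bounded degree. If $X$ is quasi-affine, then the stabilizers are affine algebraic groups.
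\end{abstract}

\maketitle

\section{Introduction.}

The automorphism group of a projective variety is an extension of a group of integer matrices by an algebraic group. For open varieties there is no such description. The model case is the plane: by the theorem of Jung and van der Kulk \cite{jung}, \cite{vdk}, the group $\Aut(k^2)$ acts on a tree with algebraic stabilizers. One would like to know whether the automorphism group of every variety is assembled from algebraic groups in a similar, finite-dimensional, way.

Gizatullin and Danilov \cite{gd} constructed trees for further affine surfaces. Lamy and Przytycki \cite{lp} constructed a contractible space for the tame subgroup of $\Aut(k^3)$. Groups of birational maps act on the complexes of \cite{blz} and \cite{lu}, but these have infinite dimension in general. Jelonek \cite{jel} proved that a quasi-affine variety which is not uniruled has a finite automorphism group, so that a point suffices there. Recent work deals with neutral components \cite{per}, with solvable subgroups \cite{ckrs}, and with log Calabi--Yau varieties \cite{liu}.

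Here we answer the question for all varieties in characteristic zero. A subgroup of $\Aut(X)$ is called \emph{bounded} if the degrees of its elements are bounded.

\begin{theo}\label{main}
Let $X$ be a variety over an algebraically closed field of characteristic zero. Then $\Aut(X)$ acts cellularly on a finite-dimensional contractible CW-complex $\cT$ such that:

1) all stabilizers are bounded,

2) the fixed set of every bounded subgroup is non-empty and contractible.

\noindent If $X$ is quasi-affine, then $\cT$ can be chosen so that all stabilizers are affine algebraic groups acting regularly on $X$.
\end{theo}

The complex $\cT$ does for $\Aut(X)$ what the symmetric space does for $GL_n(\mathbb Z)$ and the Teichm\"uller space does for a mapping class group. For instance, if $X$ is affine and is not covered by affine lines, then $\Aut(X)$ modulo a torus acts on a finite-dimensional contractible complex with finite stabilizers (Corollary \ref{rigid}). We do not claim that the action is cocompact, and our bound for $\dim\cT$ is far from optimal.

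The proof starts from the idea of \cite{jel} to let automorphisms act on a quasi-minimal model in the sense of \cite{ps}. This handles a canonical quotient of $X$. Over this quotient we attach to each polarization a fibration into log Fano varieties, as Hacon and McKernan \cite{hm} do in the Sarkisov program. We give the divisors at infinity the coefficient $1/2$. Birkar's theorem \cite{bir2} then bounds not only the fibres, as in \cite{ps} and \cite{blz}, but also the number of their components at infinity. Finally we use Bruhat--Tits buildings, as Alperin and Shalen \cite{as} did for linear groups.

\section{Terminology.}

The ground field $k$ is a fixed algebraically closed field of characteristic zero. Varieties are irreducible. We put $n=\dim X$, $K=k(X)$ and $\Gamma=\Aut(X)$.

By a \emph{subfield} we always mean a field $k\subset L\subset K$ which is algebraically closed in $K$. A \emph{model} of $L$ is a normal projective variety with function field $L$. A \emph{prime divisor of $L$} is the valuation $L^*\to\mathbb Z$ given by a prime divisor on some model. We write $\cD(Y)$ for the set of prime divisors which appear on $Y$. The restriction of a prime divisor $v$ to a smaller subfield is either trivial or a multiple of a prime divisor $w$. In the second case $v$ \emph{lies over} $w$. A \emph{polarization} of $L$ is the numerical class of a big semiample divisor on a model of $L$, identified with its pull-backs to higher models.

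The degree of $g\in\Gamma$ is $g^*A\cdot A^{n-1}$, where $A$ is ample on a smooth model of $K$. Boundedness does not depend on these choices, and it passes to overgroups of finite index. By Weil's regularization theorem (\cite{weil}, see \cite[Section 2]{can}), a bounded group acts regularly on some smooth model $Y$ of $K$, with finite image in $\Aut(Y)/\Aut^0(Y)$.

For a pseudo-effective $\mathbb R$-divisor $M$ on a smooth projective variety, $\sigma_E(M)\ge0$ denotes Nakayama's asymptotic multiplicity along a prime divisor $E$. We use the following facts from \cite[Chapters III and V]{nak}.

(N1) The function $\sigma_E$ is homogeneous, subadditive and lower semicontinuous on the cone of pseudo-effective classes. We have $\sigma_E(M)\le\mult_EM$ for $M\ge0$. For given $M$, only finitely many $\sigma_E(M)$ are non-zero.

(N2) Let $p$ be a birational morphism of smooth projective varieties and let $G\ge0$ be $p$-exceptional. Then $\sigma_E(p^*M+G)=\sigma_E(M)$ if $E$ is not exceptional, and $\sigma_E(p^*M+G)\ge\mult_EG$ if it is.

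(N3) Let $D\ge0$. If $h^0(mD+A)$ is bounded in $m$ for every divisor $A$, then $\sigma_E(D)=\mult_ED$ for all $E$.

Let $\cE$ be the classifying space of $\Gamma$ for the family of bounded subgroups (see \cite{luck}). It is a $\Gamma$-CW-complex, a priori of infinite dimension, with properties 1) and 2) of Theorem \ref{main}. For $\Lambda\subset\Gamma$ it admits a $\Lambda$-map to every $\Lambda$-space in which all bounded subgroups of $\Lambda$ have non-empty contractible fixed sets.

Let $\mathcal C$ be a conjugation-invariant class of subgroups of $\Lambda$. We call $\Lambda$ \emph{$d$-reducible to $\mathcal C$} if there is a $\Lambda$-map from $\cE$ to a simplicial $\Lambda$-complex whose simplices have at most $d$ vertices and whose vertex stabilizers belong to $\mathcal C$.

\section{Complete sets of prime divisors.}

In this section we replace compactifications by sets of valuations.

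\begin{defi}
A set $V$ of prime divisors of $L$ is admissible if it differs from $\cD(Y)$ by finitely many elements, for one and hence for every model $Y$. It is complete if moreover the $k$-space
$$\mathcal L_V(m)=\{a\in L: v(a)\ge -m_v\ \text{ for all } v\in V\}$$
is finite-dimensional for every finitely supported function $m:V\to\mathbb Z$.
\end{defi}

An admissible set which contains $\cD(Y)$ for some model $Y$ is complete. We write $\cO_w$ for the valuation ring of $w$.

\begin{lem}\label{lattice}
Let $L'\subset L$ be subfields, and let a prime divisor $v$ of $L$ lie over a prime divisor $w$ of $L'$. If $U\subset L$ is a finite-dimensional $L'$-subspace, then $\{a\in U:v(a)\ge m\}$ is an $\cO_w$-lattice in $U$ for every $m\in\mathbb Z$.
\end{lem}

\begin{proof}
Let $d$ be the transcendence degree of $L/L'$. The extension of residue fields also has transcendence degree $d$. Choose $d$ elements of $\cO_v$ whose residues are algebraically independent over the residue field of $w$. They remain algebraically independent over the completion $\widehat{L'}\subset\widehat L$. Hence $L$ and $\widehat{L'}$ are free over $L'$. As $L/L'$ is regular, they are linearly disjoint. So $v$ defines a norm on $U\otimes\widehat{L'}$, and all norms on this space are equivalent.
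\end{proof}

\begin{pr}\label{extend}
Let $L'\subset L$ be subfields, and let $F$ be a normal projective $L'$-variety with function field $L$. Let $V'$ be a complete set for $L'$. Suppose that an admissible set $V$ for $L$ contains all prime divisors of $F$, and contains an element over each $w\in V'$. Then $V$ is complete.
\end{pr}

\begin{proof}
The conditions along the prime divisors of $F$ show that $\mathcal L_V(m)$ lies in a finite-dimensional $L'$-space. Let $e_1,\dots,e_s$ be a basis of this space. For each $w\in V'$ choose $v\in V$ over $w$. By Lemma \ref{lattice} there is an integer $c_w$ such that for $a_j\in L'$
$$v\Big(\sum a_je_j\Big)\ge-m_v\quad\Longrightarrow\quad w(a_j)\ge-c_w\ \text{ for all } j.$$

Represent the inclusion of fields by a morphism of models $Y\to Y'$. Over a dense open subset of $Y'$ the fibres are integral, and the $e_j$ restrict to linearly independent rational functions on them. All but finitely many $w$ are divisors of $Y'$ which meet this open set and satisfy $v\in\cD(Y)$ and $m_v=0$. For these we can take $c_w=0$. Therefore $\mathcal L_V(m)\subset\bigoplus_j\mathcal L_{V'}(c)e_j$ has finite dimension.
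\end{proof}

Let $I(K)$ be the set of prime divisors of the smooth locus of $X$. For a subfield $L$ let $I(L)$ be the set of prime divisors of $L$ over which there lies an element of $I(K)$. A rational map from $X$ to a model of $L$ is a smooth morphism on a dense open set, so $I(L)$ is admissible. Clearly $gI(L)=I(gL)$ for $g\in\Gamma$.

\begin{defi}
A finite set $Z$ of prime divisors of $L$ completes $L$ if the set $I(L)\cup Z$ is complete.
\end{defi}

\begin{pr}\label{bounded}
Suppose that $\Lambda\subset\Gamma$ preserves a finite set $Z$ which completes $K$.

1) If $X$ is quasi-affine, then $\Lambda$ preserves a finite-dimensional subspace of $\cO(X)$ which defines an embedding of $X$. In particular $\Lambda$ is bounded.

2) In general $\Lambda$ acts on a free abelian group of rank at most $\rho+|Z|$, where $\rho$ depends only on $X$. A subgroup of $\Lambda$ is bounded if and only if it acts through a finite group.
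\end{pr}

\begin{proof}
1) The spaces $\{a\in\cO(X):v(a)\ge-m\text{ for all }v\in Z\}$ are finite-dimensional and $\Lambda$-invariant, and they exhaust $\cO(X)$.

2) Put $V=I(K)\cup Z$. Fix a smooth model of $K$ on which all elements of $I(K)$ appear, and let $\rho$ be its Picard number. Take a smooth model $Y$ dominating it with $V\subset\cD(Y)$. Let $D$ be the sum of the elements of $\cD(Y)\setminus V$. Let $N_V$ be the quotient of $N^1(Y)$ by the components of $D$, taken modulo torsion. Its rank is at most $\rho+|Z|$.

Pull-back of divisors by $g\in\Lambda$ respects numerical equivalence. It preserves the span of the components of $D$, and modulo this span it permutes $V$. Hence $\Lambda$ acts on $N_V$. There are only finitely many effective classes of bounded degree, so bounded subgroups act through finite groups.

For the converse, note that $D$ satisfies the assumption of (N3), because $V$ is complete. By (N1), applied to $B$ and $cD-B$ with $c\gg0$, we get
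\begin{equation}\label{negative}
\sigma_E(B)=\mult_EB\quad\text{for every $\mathbb R$-divisor $B\ge0$ supported on $D$.}
\end{equation}
Let $H\subset\Lambda$ act through a finite group, and let $A$ be very ample on $Y$. For $g\in H$ we can write
$$g^*A\equiv A_g+B_g^+-B_g^-.$$
Here $A_g$ runs through a finite set, and $B_g^\pm\ge0$ are $\mathbb Q$-divisors supported on $D$ without common components. The divisor $g^*A$ is movable. Therefore $\sigma_E(A_g+B_g^+)=0$ for every component $E$ of $B_g^+$.

Suppose that the $B_g^+$ are unbounded. After rescaling, a subsequence converges to some $B\neq0$. By lower semicontinuity $\sigma_E(B)=0$ for every component $E$ of $B$, contrary to (\ref{negative}). So the $B_g^+$ are bounded, and hence so are the degrees $g^*A\cdot A^{n-1}$.
\end{proof}

The next lemma provides fixed points for bounded groups.

\begin{lem}\label{fixed}
Let $H\subset\Gamma$ be a bounded group which preserves a subfield $L\ne k$.

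1) The group $H$ fixes a polarization of $L$.

2) Suppose that $H$ also preserves a subfield $L'\subsetneq L$. Then one can attach to each prime divisor $w$ of $L'$, in an $H$-equivariant way, a non-empty finite set of prime divisors of $L$ over $w$.
\end{lem}

\begin{proof}
1) Let $Y$ be given by Weil's theorem. The closures of the general fibres of a rational map from $Y$ to a model of $L$ form a family of subvarieties. The closure $R$ of this family in the Hilbert scheme of $Y$ is an $H$-invariant projective variety with function field $L$. The Zariski closure of $H$ in $\Aut(Y)$ is an algebraic group acting on $R$, and its neutral component preserves numerical classes. So an ample class on $R$ has a finite $H$-orbit. Take the sum of this orbit and pull it back to the normalization of $R$.

2) Let $h$ be an $H$-invariant polarization of $L$. Choose a morphism of models $R\to R'$ such that $h$ is defined on $R$ and $w\in\cD(R')$. Take those $E\in\cD(R)$ over $w$ for which $h$ is big on the generic fibre of $E\to w$. There is at least one, because $R\to R'$ is flat over the generic point of $w$. A divisor which is exceptional over $R$ does not have this property. Hence the set does not depend on the models.
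\end{proof}

\section{Stiff subfields.}

Here we isolate the part of $X$ to which the method of \cite{jel} applies.

A \emph{good model} of $L$ is a smooth model $R$ such that $I(L)\subset\cD(R)$ and the sum $D_R$ of the remaining prime divisors of $R$ has simple normal crossings. Every model is dominated by a good one. If $L'\subset L$ and $\pi:R\to B$ is a morphism of good models of these fields, then $\pi^{-1}(D_B)\subset D_R$.

Let $p:R'\to R$ be a morphism of good models of the same field. All exceptional divisors $E$ lie in $D_{R'}$. For $0\le\theta\le1$ we have
\begin{equation}\label{discrep}
K_{R'}+\theta D_{R'}=p^*(K_R+\theta D_R)+\sum a_EE,\qquad a_E\ge1-\theta.
\end{equation}
Indeed, this is standard for $\theta=0$ and $\theta=1$, and it is linear in $\theta$. Thus the following notion does not depend on the good model $R$.

\begin{defi}
A subfield $L$ is stiff if $K_R+\theta D_R$ is pseudo-effective for some rational $\theta\in[0,1)$. The field $k$ is stiff.
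\end{defi}

We quote two results. The first is from \cite[Theorem 1.2, Corollaries 1.1.5 and 3.9.2]{bchm}. It is proved there in a relative form, so it also holds over the function field of a variety.

\begin{theo}\label{mmp}
Let $Y$ be smooth and projective. Let $\Theta$ vary in a rational polytope of big boundaries such that $(Y,\Theta)$ is klt.

1) If $K_Y+\Theta$ is pseudo-effective, then it has a minimal model. This model contracts exactly the divisors $E$ with $\sigma_E(K_Y+\Theta)>0$. On every weak log canonical model the divisor $K_Y+\Theta$ becomes semiample.

2) Only finitely many minimal models occur. For each of them, the $\Theta$ for which it is a weak log canonical model form a closed polytope.
\end{theo}

The second is the positivity theorem \cite[Theorem 3.4]{cp}. It is stated there on a suitable birational modification, and the form below follows by pushing forward.

\begin{theo}\label{pos}
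Let $\pi:R\to B$ be a surjective morphism of smooth projective varieties with connected fibres. Let $\cO_R(J)$ be the saturation of $\pi^*\omega_B$ in $\Omega_R^{\dim B}$. Let $\Delta$ be a rational boundary with simple normal crossings, all of whose components dominate $B$. If $K_R+\Delta$ is pseudo-effective on the generic fibre, then $K_R+\Delta-J$ is pseudo-effective.
\end{theo}

\begin{lem}\label{tower}
Let $\pi:R\to B$ be a morphism of good models of subfields $L\supset L'$. Suppose that $L'$ is stiff, and that $K_R+\theta D_R$ is pseudo-effective on the generic fibre for some $\theta<1$. Then $L$ is stiff.
\end{lem}

\begin{proof}
After increasing $\theta$ we may assume that $K_B+\theta D_B$ is pseudo-effective. Let $D^h$ be the horizontal part of $D_R$, and let $D'$ be the reduced divisor $\pi^{-1}(D_B)$. Logarithmic forms pull back to logarithmic forms. Hence $J+D'-\pi^*(K_B+D_B)$ is linearly equivalent to an effective divisor. Add to it the pseudo-effective divisors $K_R+\theta D^h-J$ and $\pi^*(K_B+\theta D_B)$. We find that
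$$K_R+\theta D^h+D'-(1-\theta)\pi^*D_B$$
is pseudo-effective. Since $\pi^*D_B\ge D'$ and $D^h+D'\le D_R$, so is $K_R+\theta D_R$.
\end{proof}

The next statement is a variant of Campana's rational quotient for pairs \cite{cam}, combined with the argument of \cite{jel}.

\begin{pr}\label{stiff}
There is a largest stiff subfield $K_*$. It is $\Gamma$-invariant and has the following properties.

1) Let $L\supsetneq K_*$ be a subfield, and let $R\to B$ be a morphism of good models of $L$ and $K_*$. Then $K_R+\frac12D_R$ is not pseudo-effective on the generic fibre.

2) There is a $\Gamma$-invariant finite set $Z_*$ which completes $K_*$.
\end{pr}

\begin{proof}
Let $L_1,L_2$ be stiff, and let $L$ be the smallest subfield containing both. We show that $L$ is stiff. Take morphisms of good models $\pi_i:R\to R_i$. Let $F$ be the generic fibre of $\pi_1$. Put $d=\dim F$, $q=\dim R_2$, and let $D'$ be the reduced divisor $\pi_2^{-1}(D_{R_2})$.

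The bundle $\Omega^1_R(\log D')|_F$ is an extension of $\Omega^1_F(\log D'|_F)$ by a trivial bundle $Q$. So we have maps
$$\pi_2^*\omega_{R_2}(D_{R_2})|_F\longrightarrow\Omega^q_R(\log D')|_F\longrightarrow\omega_F(D'|_F)\otimes\textstyle\bigwedge^{q-d}Q.$$
The composition is non-zero, because $\pi_2$ is generically finite, hence generically an immersion, on a general fibre of $\pi_1$. Thus $K_R+D'-\pi_2^*(K_{R_2}+D_{R_2})$ has a non-zero section on $F$. Add the pull-back of a pseudo-effective divisor $K_{R_2}+\theta D_{R_2}$ with $\theta<1$. As in the previous proof, it follows that $K_R+\theta D_R$ is pseudo-effective on $F$. By Lemma \ref{tower} the field $L$ is stiff.

Consequently a stiff subfield $K_*$ of maximal transcendence degree contains all the others. It is $\Gamma$-invariant because $\Gamma$ permutes the stiff subfields. Property 1) follows from Lemma \ref{tower}.

For 2) let $R$ be a good model of $K_*$, and let $M=K_R+\theta D_R$ be pseudo-effective with $\theta<1$. Put $V=\{E\in\cD(R):\sigma_E(M)=0\}$. By (\ref{discrep}) and (N2) this set is the same for all good models, so it is $\Gamma$-invariant. For $A$ ample and $\varepsilon>0$ small, (N1) shows that $M+\varepsilon A$ gives the same set. By Theorem \ref{mmp} we get $V=\cD(Y)$, where $Y$ is a minimal model for $M+\varepsilon A$. We take $Z_*=V\setminus I(K_*)$.
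\end{proof}

\section{Fano structures and buildings.}

We use Birkar's theorem \cite[Theorem 1.1]{bir2} in the following form.

\begin{theo}\label{bab}
There are an even integer $\ell>0$ and an integer $N$, depending only on $n$, with the following property. Let $(F,\frac12D)$ be a projective $\frac12$-log canonical pair of dimension at most $n$, with $D$ reduced and $-(K_F+\frac12D)$ ample. Then $-\ell(K_F+\frac12D)$ is very ample. Its degree, the dimension of its space of sections, and the number of components of $D$ are at most $N$.
\end{theo}

Indeed, Birkar's theorem bounds the varieties $F$. The degree of $D$ is at most that of $-2K_F$, so the pairs are bounded. The Cartier index is then bounded, by \cite[Lemma 2.24]{bir1} applied to small $\mathbb Q$-factorializations, and one concludes by \cite{kol}. By base change the theorem holds for geometrically integral $F$ over any field of characteristic zero.

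\begin{defi}
Let $L\supsetneq K_*$ be a subfield. A Fano structure on $L$ is a pair $(L',W)$ with the following properties.

1) $L'$ is a subfield with $K_*\subset L'\subsetneq L$, and $W$ is an $L'$-subspace of $(\det\Omega_{L/L'})^{\otimes-\ell}$ of dimension at most $N$.

2) $W$ defines a birational map onto a normal projective $L'$-variety $F_W$ of degree at most $N$.

3) At most $N$ prime divisors of $F_W$ lie outside $I(L)$.
\end{defi}

We order Fano structures by putting $(L',W)\le(L'',W')$ if either $L'\subsetneq L''$, or $L'=L''$ and $W\subset W'$. A chain in the resulting poset $P$ has at most $nN$ elements.

\begin{pr}\label{fano}
Suppose that $\Lambda\subset\Gamma$ preserves a subfield $L\supsetneq K_*$. Then $\Lambda$ is $nN$-reducible to the class of its subgroups which fix a Fano structure on $L$.
\end{pr}

\begin{proof}
Let $\Sigma$ be the infinite simplex whose vertices are the polarizations of $L$. By Lemma \ref{fixed} every bounded subgroup of $\Lambda$ has a non-empty convex fixed set in $\Sigma$. So there is a $\Lambda$-map $\cE\to\Sigma$.

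\emph{Step 1. The Fano structure attached to $x\in\Sigma$.} Choose a good model $R$ of $L$ which maps to a good model of $K_*$, and on which the polarizations occurring in $x$ are defined. Let $Y$ be its generic fibre over $K_*$, and put $\Delta=\frac12D_R|_Y$. We view $x$ as the class of a big semiample $\mathbb R$-divisor on $Y$. Let $t(x)$ be the least $t\ge0$ for which $K_Y+\Delta+tx$ is pseudo-effective. By Proposition \ref{stiff} we have $t(x)>0$. Hence
$$M(x)=K_Y+\Delta+t(x)x$$
is pseudo-effective and is not big.

Choose a general $B\ge0$ in the class $t(x)x$, so that $\Delta+B$ has simple normal crossings and coefficients at most $\frac12$. Then $(Y,\Delta+B)$ is $\frac12$-log canonical. By Theorem \ref{mmp} it has a minimal model, on which $M(x)$ defines a contraction. Let $L_x$ be the function field of the base, so that $K_*\subset L_x\subsetneq L$. Let $F'$ be the generic fibre, and put
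$$W_x=H^0\big(F',-\ell(K_{F'}+\Delta_{F'})\big).$$

The pair $(F',\Delta_{F'}+B_{F'})$ is $\frac12$-log canonical, its log canonical divisor is $\mathbb R$-linearly trivial, and $B_{F'}$ is big. Thus $F'$ is of Fano type. By \cite[Corollary 1.3.2]{bchm} the big divisor $-(K_{F'}+\Delta_{F'})$ has an ample model $F$. The birational contraction $F'\dashrightarrow F$ is crepant for the above pair. Therefore $(F,\Delta_F)$ is $\frac12$-log canonical, and $-(K_F+\Delta_F)$ is ample. The prime divisors of $F$ outside $I(L)$ are exactly the components of $\Delta_F$. By Theorem \ref{bab} the pair $(L_x,W_x)$ is a Fano structure.

Put $V_x=\{E\in\cD(Y):\sigma_E(M(x))=0\}$. This is the set of prime divisors of the minimal model. So $W_x$ is cut out by one condition for each $E\in V_x$ which is trivial on $L_x$: the order along $E$ is at least $0$ if $E\in I(L)$, and at least $\ell/2$ otherwise. By (\ref{discrep}) and (N2), neither $L_x$ nor $V_x$ depends on our choices. Hence $x\mapsto(L_x,W_x)$ is a well-defined $\Lambda$-equivariant map $\Sigma\to P$.

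\emph{Step 2. Semicontinuity.} Fix a finite-dimensional face of $\Sigma$ containing $x$. We claim that $(L_x,W_x)\le(L_y,W_y)$ for all $y$ in this face which are close to $x$.

Use one variety $Y$ for the whole face. The function $t$ is lower semicontinuous, because the pseudo-effective cone is closed. It is upper semicontinuous, because $y\ge(1-\varepsilon)x$ coordinatewise for $y$ near $x$. So the coefficient vector $t(y)y$ is close to $t(x)x$.

Apply Theorem \ref{mmp} to a polytope which is a neighbourhood of $t(x)x$ among non-negative coefficient vectors. Let $Y'$ be a minimal model for $M(y)$, and let $\Pi$ be its polytope from part 2) of that theorem. There are finitely many such polytopes, and they are closed. So for $y$ close to $x$ the polytope $\Pi$ contains $t(x)x$. Near this point $\Pi$ is a cone, so it also contains $2t(y)y-t(x)x$. Hence on $Y'$ we have
$$2M(y)=M(x)+M',$$
with $M(x)$ and $M'$ semiample. This gives $L_x\subset L_y$. Since $Y'$ is a weak log canonical model for $M(x)$, we also get $V_y=\cD(Y')\subset V_x$. If $L_x=L_y$, it follows that $W_x\subset W_y$. The claim is proved.

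\emph{Step 3. Conclusion.} Give $P$ the topology whose open sets are the upward closed sets. By Step 2 the map $\Sigma\to P$ is continuous. Let $|P|$ be the simplicial complex of chains in $P$. McCord's map $|P|\to P$ is a weak homotopy equivalence for every poset \cite{mcc}. We have $|P|^H=|P^H|$ for each $H\subset\Lambda$, so this map is a weak equivalence on all fixed sets. By the equivariant Whitehead theorem, the composition $\cE\to\Sigma\to P$ lifts up to homotopy to a $\Lambda$-map $\cE\to|P|$.
\end{proof}

The group does not act on $F_W$ over $L'$, but only semilinearly. We use buildings to control it at infinity in the base.

\begin{pr}\label{building}
Suppose that $\Lambda\subset\Gamma$ preserves $L$, a Fano structure $(L',W)$ on $L$, and a finite set $Z'$ which completes $L'$. Then $\Lambda$ is $(N|Z'|+1)$-reducible to the class of its subgroups which preserve a set $Z$ completing $L$ with $|Z|\le N+N^2|Z'|$.
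\end{pr}

\begin{proof}
For $w\in Z'$ let $\mathcal B_w$ be the Bruhat--Tits building whose vertices are the homothety classes of $\cO_w$-lattices in $W$. It is a complete CAT(0) complex of dimension less than $N$. The group $\Lambda$ acts by isometries on $\mathcal B=\prod_{w\in Z'}\mathcal B_w$, permuting the factors.

Let $v$ be a prime divisor of $L$ over $w$, and let $0\ne s_0\in W$. By Lemma \ref{lattice} the sets $\{s\in W:v(s/s_0)\ge m\}$, $m\in\mathbb Z$, are lattices. They give a finite set of vertices of $\mathcal B_w$ which depends only on $v$. Together with Lemma \ref{fixed} this shows that each bounded subgroup of $\Lambda$ has a finite orbit in $\mathcal B$. Its fixed set is therefore non-empty and convex. So there is a $\Lambda$-map from $\cE$ to the barycentric subdivision of $\mathcal B$.

It remains to consider the stabilizer of a cell of $\mathcal B$. A cell consists of at most $N$ lattice classes for each $w\in Z'$. A lattice class at $w$ defines a projective space over $\cO_w$. Take the closure of $F_W$ in it and normalize. The special fibre has degree at most $N$, so it has at least one and at most $N$ components. They are prime divisors of $L$ over $w$.

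Let $Z$ consist of all these divisors and of the prime divisors of $F_W$ outside $I(L)$. This set is preserved by the stabilizer of the cell and has at most $N+N^2|Z'|$ elements. Over each element of $I(L')$ there lies an element of $I(L)$. Hence $Z$ completes $L$ by Proposition \ref{extend}.
\end{proof}

\section{Main Result.}

We first note that reductions can be composed.

\begin{lem}\label{compose}
Let $\mathcal C,\mathcal C'$ be conjugation-invariant classes of subgroups of $\Lambda$. Suppose that $\Lambda$ is $d$-reducible to $\mathcal C$, and that each member of $\mathcal C$ is $e$-reducible to the class of its subgroups lying in $\mathcal C'$. Then $\Lambda$ is $de$-reducible to $\mathcal C'$.
\end{lem}

\begin{proof}
Write the given map $\cE\to S$ in barycentric coordinates as $x\mapsto\sum_ut_u(x)u$. For one vertex $u$ in each orbit choose a reduction $f_u:\cE\to S_u$ of its stabilizer. Transport these data to the other vertices by $\Lambda$. Let $S'$ be the union of the joins $S_{u_1}*\dots*S_{u_m}$ over all simplices $\{u_1,\dots,u_m\}$ of $S$. Its simplices have at most $de$ vertices, and its vertex stabilizers are those of the complexes $S_u$. The required map is $x\mapsto\sum_ut_u(x)f_u(x)$.
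\end{proof}

Define $c_0=|Z_*|$, $d_0=1$, and
$$c_j=N+N^2c_{j-1},\qquad d_j=nN\,d_{j-1}(Nc_{j-1}+1).$$
These sequences are increasing and depend only on $n$ and $|Z_*|$.

\begin{pr}\label{induction}
Suppose that $\Lambda\subset\Gamma$ preserves a subfield $L\supset K_*$ of transcendence degree at most $j$ over $K_*$. Then $\Lambda$ is $d_j$-reducible to the class of its subgroups which preserve a set of at most $c_j$ elements completing $L$.
\end{pr}

\begin{proof}
If $L=K_*$, this is Proposition \ref{stiff}. Otherwise Proposition \ref{fano} reduces $\Lambda$ to subgroups which fix a Fano structure $(L',W)$. By induction on $j$, applied to $L'$, each of them is $d_{j-1}$-reducible to subgroups which also preserve a set of at most $c_{j-1}$ elements completing $L'$. To these we apply Proposition \ref{building}. We conclude by Lemma \ref{compose}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
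Apply Proposition \ref{induction} with $\Lambda=\Gamma$ and $L=K$. It reduces $\Gamma$ to subgroups $\Lambda'$ which preserve a set of at most $c_n$ elements completing $K$.

By Proposition \ref{bounded} each $\Lambda'$ acts on a lattice of rank at most $\rho+c_n$. Consider the space of positive definite forms on this lattice, with an invariant triangulation. By the same proposition the stabilizers in $\Lambda'$ are bounded, and bounded subgroups have non-empty convex fixed sets. So Lemma \ref{compose} gives a finite-dimensional simplicial $\Gamma$-complex $S$ with bounded vertex stabilizers, and a $\Gamma$-map $f:\cE\to S$.

If $X$ is quasi-affine, we omit the last reduction. In this case the stabilizer $\Gamma_u$ of a vertex $u$ preserves a finite-dimensional space $U\subset\cO(X)$ which embeds $X$. The Zariski closure $G_u$ of $\Gamma_u$ in $GL(U)$ preserves $X$. Thus $G_u$ is an affine algebraic subgroup of $\Gamma$, and it does not depend on $U$. Identify each vertex $u$ with all $gu$, $g\in G_u$, and replace $S$ by its image. The stabilizer of the class of $u$ is exactly $G_u$. The stabilizer of a simplex is a finite extension of a finite intersection of such groups, so it is again affine algebraic.

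In both cases, after barycentric subdivision, $S$ is a $\Gamma$-CW-complex with bounded stabilizers. Hence there is a $\Gamma$-map $s:S\to\cE$. We may assume that $f$ and $s$ are cellular. Let $\cT$ be the mapping telescope of
$$S\xrightarrow{\,fs\,}S\xrightarrow{\,fs\,}S\xrightarrow{\,fs\,}\cdots.$$
It has dimension $\dim S+1$ and the same stabilizers as $S$. Let $H$ be a bounded subgroup. Then $S^H$ is non-empty, and the restriction of $fs$ to $S^H$ factors through the contractible space $\cE^H$. So the telescope $\cT^H$ is contractible. For $H=1$ this shows that $\cT$ is contractible.
\end{proof}

\begin{re}
{\rm If $X$ is quasi-affine and not uniruled, then $K=K_*$ by \cite{bdpp}. The complex $S$ is then a point, so $\Aut(X)$ is an affine algebraic group. It is finite because $X$ is not uniruled. Thus the theorem of \cite{jel} is contained in the case $j=0$ of the induction.}
\end{re}

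\begin{re}
{\rm The dimension of $\cT$ cannot be bounded in terms of $n$ alone. Let $C$ be the affine line with $r$ points removed, and let $X=C\times k^*$. The maps $(x,y)\mapsto(x,u(x)y)$, where $u$ is a monic unit on $C$, form a group $\mathbb Z^r$. It has no non-trivial bounded subgroup, so it acts freely on $\cT$. Hence $\dim\cT\ge r$.}
\end{re}

\begin{cor}
For every variety $X$ there is a number $d$ such that each subgroup $\Lambda\subset\Aut(X)$ satisfies
$$\cd\Lambda\le d+\sup\{\cd H: H\subset\Lambda\text{ bounded}\}.$$
Here $\cd$ is the cohomological dimension over any fixed commutative ring.
\end{cor}

\begin{proof}
Take $d=\dim\cT$ and use the spectral sequence of the action on $\cT$.
\end{proof}

\begin{cor}\label{rigid}
Let $X$ be an affine variety without non-trivial $\mathbb G_a$-actions, for example one which is not covered by affine lines. Let $T$ be the maximal torus of $\Aut(X)$. Then $\Aut(X)/T$ acts on a finite-dimensional contractible complex with finite stabilizers. In particular it has finite rational cohomological dimension, and each of its torsion-free subgroups has a finite-dimensional classifying space.
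\end{cor}

\begin{proof}
By \cite[Theorem 2.1]{ag} there is a torus $T\subset\Aut(X)$ which contains all subtori, and it is therefore normal. The group $\Aut(X)/T$ acts on the contractible complex $\cT^T$. The stabilizer in $\Aut(X)$ of a cell of $\cT^T$ is an affine algebraic group $G\supset T$ which contains no $\mathbb G_a$. Its neutral component is a torus, hence equals $T$. So $G/T$ is finite.
\end{proof}

\end{document}
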